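\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Rel}{{\rm Rel}}
\newcommand{\sym}{{\rm sym}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\title{\bf Function fields of elliptic algebras\\ as fields of difference operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove an elliptic Gelfand--Kirillov theorem. It concerns the algebras $Q_{n,k}(E,\tau)$ that Feigin and Odesskii built from Belavin's R-matrix. Put $c=\gcd(n,k+1)$. We show that the noncommutative function field of $Q_{n,k}(E,\tau)$ is generated by $(n-c)/2$ mutually commuting copies of the function field of the Sklyanin plane and by $c-1$ central variables. This holds whenever the algebra is a domain of the expected dimension. In particular it holds for all but countably many $\tau$, and for all $\tau$ with $n\tau\ne0$ if $k=1$. The proof uses a factorized L-operator with several weight spaces, which we invert by means of stable bundles over a skew field. We also solve the Noether problem for elliptic difference operators of type A.
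\end{abstract}

\section{Introduction}

In \cite{GK}, Gelfand and Kirillov showed that the skew field of fractions of $U(gl_N)$ is generated by $N(N-1)/2$ mutually commuting Weyl pairs and $N$ central variables. The trigonometric counterpart is also known. Futorny and Hartwig \cite{FH} treated $U_q(gl_N)$ by first computing the field of symmetric $q$-difference operators.

This paper deals with the elliptic level.

The algebras there come from Belavin's R-matrix. The first was Sklyanin's algebra of L-operators \cite{Sk}. Feigin and Odesskii \cite{OF} placed it in a family $Q_{n,k}(E,\tau)$ of deformations of the polynomial ring in $n$ variables, indexed by coprime integers $n>k\geq1$, an elliptic curve $E$ and a point $\tau$. The homological properties of these algebras are studied in \cite{TV,CKS3}.

Much less is known about their fields of fractions. For $n=3$ one meets a new skew field, the function field of the Sklyanin plane, which has its own place in Artin's list \cite{A}. Its relation to noncommutative quadrics and to symmetric difference operators in one variable is understood \cite{Sk,PV,Ra}. In higher dimension Polishchuk \cite{P1} found certain birational maps between the Poisson limits. We know of no description of the skew fields themselves.

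On the other hand, Hasegawa \cite{H} realized the L-operator by difference operators on the weight space of type A. He obtained Ruijsenaars' system from it, and asked where this weight space comes from. One may then ask: ``with enough weight spaces, do difference operators give the whole field of fractions of an elliptic algebra, and what is that field?''

We answer both parts. Let $c=\gcd(n,k+1)$, and let $\cS$ be the function field of $Q_{3,1}(E,n\tau/3)$. The function field of $Q_{n,k}(E,\tau)$ turns out to be
$$
{\rm Frac}\left(\cS^{\otimes (n-c)/2}\otimes\C[t_1,\dots,t_{c-1}]\right).
$$
So $\cS$ plays the part of the Weyl field, and no further skew fields occur in higher dimension. The only hypothesis, besides $n\tau\neq0$, is that the algebra is a domain of Gelfand--Kirillov dimension $n$. This is always so for $k=1$, and for any $k$ it is so outside a countable set of $\tau$.

\medskip
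The paper is arranged as follows. Section 2 recalls the algebras and Odesskii's form of the R-matrix. In Section 3 we construct a factorized operator with many weight spaces (Theorem 1). In Section 4 we read it as a product of morphisms in the derived category of $E$. A Euclidean algorithm for lattice triangles selects the weight spaces, and the factors can then be recovered from their product. In Section 5 we show that the null vectors of the resulting L-operator satisfy the relations of $Q_{n,k}$. This gives the main result (Theorem 2) and the solution of the elliptic Noether problem (Theorem 3). Section 6 contains the birational classification and the relation to Ruijsenaars' operators, and Section 7 lists what remains open. A growth estimate is proved in the Appendix.

The use of morphisms between stable bundles goes back to \cite{FO}, and the rotation of exact triangles at the Poisson level is due to \cite{P1}.

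\section{Review of the elliptic algebras}

Let $E=\C/\Gamma$, and let $\theta$ be the odd Jacobi theta function with $\theta'(0)=1$. Fix coprime integers $n>k\ge1$. Throughout the paper
$$
\hbar:=n\tau\notin\Gamma .
$$
The algebra $Q=Q_{n,k}(E,\tau)$ has generators $x_i$ ($i\in\Z/n\Z$) of degree one and relations
$$
\sum_{l\in\Z/n\Z}\frac{\theta_{j-i+(k-1)l}(0)}{\theta_{j-i-l}(-\tau)\,\theta_{kl}(\tau)}\,x_{j-l}x_{i+l}=0,
$$
where the $\theta_i$ are the theta functions of order $n$ in \cite{CKS1}. We use the following facts.
\begin{itemize}
\item We have $Q^{op}=Q_{n,k}(E,-\tau)\simeq Q$. The space of relations extends holomorphically to $\tau=0$, where it defines the polynomial ring \cite{CKS1}.
\item If $\tau$ has infinite order, the Hilbert series of $Q$ is $(1-t)^{-n}$ \cite{CKS3}.
\item If $k=1$, then $Q$ is a domain with this Hilbert series for every $\tau$ \cite{TV}.
\end{itemize}
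Call $\tau$ {\em admissible} if $\hbar\notin\Gamma$ and $Q$ is a domain of Gelfand--Kirillov dimension $n$.

\begin{lem}\label{adm}
All but countably many $\tau$ are admissible.
\end{lem}

\pf Fix $d,e$. The spaces $Q_d,Q_e,Q_{d+e}$ have their generic dimensions at $\tau=0$. So they form vector bundles on the complement of a discrete set not containing $0$. The pairs of zero divisors form a closed analytic subset of ${\bf P}(Q_d)\times{\bf P}(Q_e)$. Its projection to the $\tau$-line is analytic and misses $0$, hence is countable. \qed

For admissible $\tau$ the algebra $Q$ is an Ore domain. Its {\em function field} is
$$
D(Q):=\{ab^{-1}\mid a,b\in Q_d,\ b\ne0,\ d\ge0\}.
$$
A {\em representation} of $Q$ in a skew field $F\supset\C$ is a sequence of linear maps $\xi_m:Q_1\to F$ ($m\in\Z$) such that $\sum\xi_m(u_1)\xi_{m+1}(u_2)=0$ for every relation $\sum u_1\otimes u_2$. We extend it by $\xi_m(u_1\cdots u_d)=\xi_m(u_1)\cdots\xi_{m+d-1}(u_d)$. It is {\em faithful} if $\xi_0$ is injective on each $Q_d$. In that case
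\begin{equation}\label{emb}
ab^{-1}\mapsto\xi_0(a)\xi_0(b)^{-1}
\end{equation}
is an embedding of $D(Q)$ in $F$.

\medskip
A {\em chain} is a sequence $v_0,\dots,v_{g+1}$ in $\Z^2$ with $\det(v_{j-1},v_j)=1$ and $\det(v_0,v_j)>0$ for $j\geq1$. Define $n_j$ by $v_{j-1}+v_{j+1}=n_jv_j$. For $y_0,y_{g+1}\in\C$, let $V(y_0,y_{g+1})$ be the space of entire functions of $y_1,\dots,y_g$ which have, in each $y_j$, the quasi-periodicity of
$$
\theta(y_j)^{n_j-1}\theta(y_j-y_{j-1}-y_{j+1}).
$$
It is the space of sections of an ample line bundle on $E^g$, and its dimension is $\det(v_0,v_{g+1})$.

Put $\phi(x,y)=\theta(x+y)/\theta(x)\theta(y)$. We define
$$
R:V(y_0,x_{g+1})\otimes V(x_0,y_{g+1})\to V(x_0,x_{g+1})\otimes V(y_0,y_{g+1})
$$
by
\begin{equation}\label{R}
RH=\sum_{j=0}^g\phi(x_j-y_j,\,y_{j+1}-x_{j+1})\,
H(y_1,\dots,y_j,x_{j+1},\dots,x_g;\ x_1,\dots,x_j,y_{j+1},\dots,y_g).
\end{equation}
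Each term has the required quasi-periodicity. For $1\le j\le g$ the poles at $x_j=y_j$ cancel between the terms $j-1$ and $j$. Let
$$
\Rel(\alpha,\beta)\subset V(\alpha,\beta)\otimes V(\alpha+\hbar,\beta+\hbar)
$$
be the image of $R$.

Now take a chain with all $n_j\geq2$ and $n/k=n_1-1/(n_2-\cdots-1/n_g)$. We call it the {\em chain of $n/k$}. It satisfies $v_{g+1}=nv_1-kv_0$. Odesskii's identity (\cite{O}, proved in detail in \cite{CKS2}) says that (\ref{R}) is then Belavin's R-matrix. We need the following consequence; the sign of $\tau$ does not matter, by the first fact above.
\begin{quote}
For the chain of $n/k$ and any $\alpha,\beta$ there are isomorphisms $Q_1\simeq V(\alpha+m\hbar,\beta+m\hbar)$, $m\in\Z$, such that the $m$-th and the $(m+1)$-st together carry the relations of $Q$ onto $\Rel(\alpha+m\hbar,\beta+m\hbar)$.
\end{quote}

\section{The factorized operator}

\subsection{Construction}

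For $\ell\ge1$ let $\mathfrak h_\ell=\{\lambda\in\C^\ell\mid\sum\lambda_i=0\}$. As in \cite{H}, let $T_i$ be the shift $\lambda_{i'}\mapsto\lambda_{i'}+\hbar(\delta_{ii'}-1/\ell)$. Put $\Delta_i=\prod_{i'\ne i}\theta(\lambda_i-\lambda_{i'})$.

A {\em marked chain} is a chain with multiplicities $\ell_j\ge1$ such that $\ell_0=\ell_{g+1}=1$ and no two adjacent ones exceed $1$. A node $j$ is {\em simple} if $\ell_j=1$, and {\em multiple} otherwise. Each node has its own variables $\lambda_{j,i}$ and shifts $T_{j,i}$; at a simple node $\lambda=0$ and $T=\Delta=1$. The meromorphic functions on $\prod\mathfrak h_{\ell_j}$ and the shifts generate a noetherian domain. Let $\FF$ be its skew field of fractions.

Given constants $p=(p_0,\dots,p_{g+1})$, put $\nu_{j,i}=\lambda_{j,i}+p_j$ and
\begin{equation}\label{Xi}
\Xi_p(\psi):=\sum_{i_1,\dots,i_g}\Big(\prod_{j=1}^g\Delta_{j,i_j}^{-1}T_{j,i_j}\Big)\,\psi(\nu_{1,i_1},\dots,\nu_{g,i_g})\in\FF,
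\qquad\psi\in V(p_0,p_{g+1}).
\end{equation}
Define $p'$ by $p'_j=p_j+\hbar/\ell_j$.

Suppose that the chain is prolonged backwards to a chain $w_0,\dots,w_e=v_0,v_1,\dots,v_{g+1}$. Write $U$ for the spaces attached to $w_0,\dots,w_e$, and $W$ for those attached to the whole. Setting the variable at $v_0$ equal to $\alpha$ gives a map
$$
W(\gamma,\delta)\to U(\gamma,\alpha)\otimes V(\alpha,\delta),\qquad\psi\mapsto\psi|_\alpha=\sum\psi'\otimes\psi''.
$$
Our L-operator, with spectral parameter $\gamma$, is
$$
L_p:W(\gamma,p_{g+1})\to U(\gamma,p_0)\otimes\FF,\qquad L_p\psi=(1\otimes\Xi_p)(\psi|_{p_0}).
$$

\begin{thm}\label{RLL}
The map $u_1\otimes u_2\mapsto\Xi_p(u_1)\Xi_{p'}(u_2)$ vanishes on $\Rel(p_0,p_{g+1})$. Moreover
$$
(L_p\otimes L_{p'})\,R_W=R_U\,(L_p\otimes L_{p'}),
$$
where $R_W,R_U$ are the operators (\ref{R}) for $W$ and $U$, and the coefficients of $L_p$ stand to the left of those of $L_{p'}$.
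\end{thm}

\pf At a simple node the map evaluates at $(x_j,y_j)=(p_j,p_j+\hbar)$. Since $\phi(-\hbar,\hbar)=0$, the term $j$ of (\ref{R}) vanishes if $j$ and $j+1$ are both simple.

The other terms fall into pairs $j-1,j$ with $j$ multiple. As a function of $(x,y)=(x_j,y_j)$, the sum of such a pair is $H_0=\theta(y-x-\hbar)H_1$ with $H_1$ entire and symmetric. Put $\mu_i=\nu_i+\hbar-\hbar/\ell$. The operators at this node send $H_0$ to
$$
\sum_{i,i'}H_0(\mu_i,\mu_{i'}+\hbar\delta_{ii'})\,\Delta_i^{-1}T_i\Delta_{i'}^{-1}T_{i'}.
$$
The terms with $i=i'$ vanish. For $i\ne i'$, the operator $\Delta_i^{-1}T_i\Delta_{i'}^{-1}T_{i'}$ is an expression symmetric in $i,i'$ divided by $\theta(\lambda_i-\lambda_{i'})\theta(\lambda_{i'}-\lambda_i-\hbar)$. So the terms $(i,i')$ and $(i',i)$ cancel. This proves the first assertion.

In $R_W$, the terms with $j<e$ make up $R_U$. The remaining terms, as functions of the variables after $v_0$, give an element of $\Rel(p_0,p_{g+1})$. The second assertion follows. \qed

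{\bf Remark.} For $g=1$ the first assertion is the functional realization of $Q_{n,1}$ due to Feigin and Odesskii; see \cite{O}.

\subsection{Symmetric difference operators}

Fix $\ell\geq2$. Let $K$ be the function field of $\{\lambda\in E^\ell\mid\sum\lambda_i=0\}$. Its subfield $K^\sym$ of $S(\ell)$-invariants is the function field of a complete linear system ${\bf P}^{\ell-1}$. Put
$$
\cK_\ell:=\big(\mbox{the skew field generated by $K$ and all $T_i^{-1}T_{i'}$}\big)^{S(\ell)} .
$$
Thus $\cK_\ell$ is the field of symmetric difference operators with elliptic coefficients and with shifts in $\hbar$ times the root lattice. We put $\cK_1=\C$.

The functions
\begin{equation}\label{kappa}
\kappa_i:=\Delta_i^{-1}\,\theta(\lambda_i)^\ell\prod_{i'=1}^\ell\theta(\lambda_{i'})
\end{equation}
lie in $K$, because $\sum_{i'}(\lambda_i-\lambda_{i'})^2=\ell\lambda_i^2+\sum_{i'}\lambda_{i'}^2$ on $\mathfrak h_\ell$. The next lemma will let us replace $\Delta_i^{-1}$ by $\kappa_i$.

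\begin{lem}\label{gauge}
For each meromorphic function $\rho\neq0$ on $\C$ there are meromorphic functions $G,G'\neq0$ on $\mathfrak h_\ell$ such that $T_i\,\rho(\lambda_i)=G'\,T_i\,G$ for all $i$.
\end{lem}

\pf The equation $\gamma(z+\hbar)=\rho(z)\gamma(z)$ has a nonzero meromorphic solution \cite{Pr}. Take $G=\prod_i\gamma(\lambda_i+\hbar)$ and $G'=\prod_i\gamma(\lambda_i+\hbar-\hbar/\ell)^{-1}$. \qed

Let $\cP$ be the space of symmetric elements of $\sum_iKT_i$, and fix $0\neq P\in\cP$.

\begin{lem}\label{gen}
The set $P^{-1}\cP$ generates the skew field $\cK_\ell$.
\end{lem}

\pf Let $F'\subset\cK_\ell$ be the skew field it generates. Then $K^\sym\subset F'$. We use Galois descent: a $K$-space with a semilinear action of $S(\ell)$ is obtained from its invariants by extension of scalars.

Let $P=P_1,\dots,P_\ell$ be a left $K^\sym$-basis of $\cP$. Consider the equations $\sum_a(P^{-1}x_a)\eta_a=0$, one for each relation $\sum x_aP_a=0$ with $x_a\in\cP$. Their coefficients lie in $F'$. By descent, a solution $(\eta_a)$ in $\FF$ also satisfies the equations for relations with $x_a\in\sum KT_i$. So the left $K$-linear map $\eta:P_a\mapsto\eta_a$ satisfies $T_i\eta(T_{i'})=T_{i'}\eta(T_i)$, and is therefore a right multiplication.

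Hence the solutions form the line $(P_a)\FF$, and the normalized solution $(P_aP^{-1})$ has its entries in $F'$. Thus $\cP P^{-1}\subset F'$, so $PF'P^{-1}\subset F'$, and so $\cP^dP^{-d}\subset F'$ for all $d$.

Let $\widetilde\cP_d$ be the $K$-span of the monomials of degree $d$ in the $T_i$. By induction $\cP^dK=\widetilde\cP_d$, so $\cP^d$ is the space of all its symmetric elements. Let $x\in\cK_\ell$. Since $T_1\cdots T_\ell=1$, the right $K$-space $\{b\in\widetilde\cP_d\mid xb\in\widetilde\cP_d\}$ is nonzero when $d$ is a large multiple of $\ell$. It contains a symmetric $b\ne0$. Then $x=(xb)b^{-1}\in F'$. \qed

The tensor product over $\C$ of the fields $\cK_{\ell_j}$ or $K_j^\sym$ attached to different nodes embeds in $\FF$; this is seen by clearing denominators at each node. It is noetherian, being the ring of invariants of a finite group in a localization of a noetherian ring. So the skew field generated by these fields is the field of fractions of their tensor product. We denote it by $\hot$.

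\begin{lem}\label{growth}
At each multiple node choose either $\cK_{\ell_j}$ or $K_j^\sym$. Let $F_0$ be the skew field they generate, and let $N\geq1$ be the sum of the corresponding numbers $2(\ell_j-1)$ or $\ell_j-1$. Let $\xi$ be a representation of $Q$ in $\FF$ such that
\begin{itemize}
\item[(i)] $\dim\xi_m(Q_d)$ does not depend on $m$;
\item[(ii)] the ratios $a^{-1}b$ with $a,b\in\xi_0(Q_1)$ generate a conjugate of $F_0$.
\end{itemize}
If $Q$ is a domain of Gelfand--Kirillov dimension $N+1$, then $\xi$ is faithful.
\end{lem}

The proof is in the Appendix.

\section{Factorization of morphisms}

\subsection{Stable objects}

We use standard facts about $\cD=D^b({\rm Coh}\,E)$; see \cite{P2}. An object $M$ has a class $({\rm rk}\,M,\deg M)\in\Z^2$. It also has a point $y(M)\in E$, the sum of a divisor of $\det M$. Both are additive in exact triangles.

For a primitive vector $v$ with a chosen argument, and $y\in E$, there is a unique stable object $X_v(y)$ with these invariants. It is a shifted stable sheaf, with endomorphism ring $\C$. The shift $[1]$ adds $\pi$ to the argument. The space $\Hom(X_v(y),X_w(y'))$ has dimension $\det(v,w)$ if $0<\arg w-\arg v<\pi$. It vanishes if $\arg w<\arg v$, and also if the arguments agree and $y\ne y'$. If $0<\arg w-\arg v<\pi$ and $\det(v,w)=1$, the nonsplit extension of $X_w(y')$ by $X_v(y)$ is $X_{v+w}(y+y')$.

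The twists by $\cO$ and $\cO_0$ preserve $y(M)$ and generate an action of $SL_2(\Z)$ on classes. So any given $v$ can be {\em made vertical}, which means that $X_v(y)=\cO_y$. The stable objects whose argument lies less than $\pi$ below that of $v$ are then vector bundles. Those less than $\pi$ above are vector bundles shifted by $[1]$.

Translations and line bundles of degree zero give, for each $\chi\in\Hom(\Z^2,E)$, an autoequivalence $t_\chi$ with $t_\chi X_v(y)\simeq X_v(y+\chi(v))$.

Along a chain each $\Hom(X_{v_{j-1}}(y_{j-1}),X_{v_j}(y_j))$ is a line.

\begin{lem}\label{dict}
If $\arg u<\arg v<\arg w<\arg u+\pi$, then $\Hom(X_u(\alpha),X_w(\beta))$ is spanned by the composites through the objects $X_v(y)$, $y\in E$. For a chain, pairing with the composites through $X_{v_1}(y_1),\dots,X_{v_g}(y_g)$ gives an isomorphism
$$
\Hom(X_{v_0}(y_0),X_{v_{g+1}}(y_{g+1}))^*\simeq V(y_0,y_{g+1}).
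$$
\end{lem}

\pf Make $v$ vertical, so that $X_u(\alpha)=\cB$ and $X_w(\beta)=\cC[1]$ with $\cB,\cC$ vector bundles. The dual of $\Hom(\cB,\cC[1])$ is $\Hom(\cC,\cB)$. Pairing with the composites through $\cO_y$ is evaluation at $y$. This gives the first assertion.

For a chain, the duals of the lines multiply to a line bundle on $E^g$. Make $v_j$ vertical. Its neighbours become $L$ and $L'[1]$ with $L,L'$ line bundles. On the $j$-th coordinate curve our bundle is $L\otimes L'^{-1}$, which has degree $n_j$ and point $y_{j-1}+y_{j+1}$. By the seesaw theorem it is the bundle that defines $V$. The resulting map is injective by the first assertion, and the dimensions agree. \qed

Under this lemma, restriction of a variable is dual to composition. The $t_\chi$ with $\chi(v_0)=\chi(v_{g+1})=0$ act on $V$ through its theta group, hence irreducibly.

\medskip
For a skew field $F\supset\C$, let $\cD_F$ be the bounded derived category of coherent right $\cO_E\otimes F$-modules. The autoequivalences above act on it. We write $M_F=M\otimes F$ for $M\in\cD$, and call such objects, and the morphisms coming from $\cD$, {\em constant}. We have
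$$
\Hom(M_F,N_F)=\Hom(M,N)\otimes F,\qquad(f\otimes a)(g\otimes b)=fg\otimes ab.
$$
A point $\nu$ of $E$ over a commutative subfield $K\subset F$ gives an object $X_v(\nu)\otimes_KF$. The vanishing of $\Hom$ for $\arg w<\arg v$ remains true for these objects, as one sees by making $v$ vertical.

Morphisms from or to a constant object commute with extension of $F$. In particular, an object which becomes a constant stable object over a larger skew field is already one.

\subsection{Subdivision of a triangle}

A {\em triangle} is a pair $(d,d')$ in $\Z^2$ such that $N=\det(d,d')>0$ and $b=d'-d$ is primitive. It is {\em elementary} if $d=\ell v$ and $d'=\ell'v'$ with $\det(v,v')=1$ and $\min(\ell,\ell')=1$.

There is a unique $b_1$ with $\det(b_1,b)=1$ and $0\le N_1:=\det(d,b_1)<N$. If $N_1=0$ then $d=Nb_1$, and if $N_1=1$ then $d'=Nb_1$. In both cases the triangle is elementary.

If $N_1>0$ we may {\em cut} the triangle into $(d,d+b_1)$ and $(d+b_1,d')$. These are triangles of determinants $N_1$ and $N-N_1+1$. With $b_2=b-b_1$ we have $\det(b_1,b_2)=1$ and
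\begin{equation}\label{args}
\arg d<\arg(d+b_1)<\arg b_1<\arg b<\arg b_2<\arg d+\pi .
\end{equation}

When $N_1\geq2$ both determinants are less than $N$. So repeated cuts produce vectors $d=d_0,d_1,\dots,d_s=d'$ with every $(d_{j-1},d_j)$ elementary. Write $d_j=\ell_jv_j$ with $v_j$ primitive. Then $(v_j)$ is a chain, and no two adjacent $\ell_j$ exceed $1$. We call $[i,j]$ a {\em block} if the triangle $(d_i,d_j)$ occurs at some stage.

Assume from now on that $d_0$ is primitive. The sum of the numbers $\det-1$ is unchanged by a cut. Hence
\begin{equation}\label{count}
N=2r+\ell_s,\qquad r:=\sum_{0<j<s}(\ell_j-1).
\end{equation}
If $\ell_1>1$, one more cut, at $d_0+v_1$, makes $\ell_1=1$.

We prolong the chain by a simple node $d_{s+1}=v_{s+1}$. By adding a large multiple of $v_s$ to $v_{s+1}$ we arrange that
\begin{equation}\label{last}
\arg v_{s+1}<\arg(d_{s+1}-d_s)<\arg(d_s-d_0).
\end{equation}
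We now have a marked chain with $g=s$.

\subsection{The cones}

Let $F\subset\FF$ be the skew field generated by the fields $K_j$ of elliptic functions at the multiple nodes and by all the shifts. Put $K_j=\C$ at a simple node. In $\cD_F$ define
$$
D_j:=\bigoplus_{i=1}^{\ell_j}X_{v_j}(\nu_{j,i})\otimes_{K_j}F,\qquad
f_j:=\big[\sigma_{j-1,i}\,\varepsilon_j(\nu_{j-1,i},\nu_{j,i'})\big]_{i',i}:D_{j-1}\to D_j .
$$
Here $\sigma_{j,i}=\kappa_{j,i}T_{j,i}$ at a multiple node and $\sigma_{j,1}=1$ at a simple one. The morphism $\varepsilon_j(y,y')$ generates the line $\Hom(X_{v_{j-1}}(y),X_{v_j}(y'))$. At least one of its arguments is constant, and it depends rationally on the other. Put $f=f_{s+1}\cdots f_1$.

A change of the $\varepsilon_j$ amounts to multiplying each $\sigma_{j,i}$ on the right by a function of $\nu_{j,i}$ alone. By Lemma \ref{gauge} it does not change the isomorphism class of the sequence $(D_j,f_j)$ over $\FF$. In the same way, (\ref{kappa}) and Lemmas \ref{gauge} and \ref{dict} give
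\begin{equation}\label{conj}
\Xi_p=G'fG
\end{equation}
for some nonzero meromorphic functions $G,G'$. If $\ell_1=1$, then $G$ can be taken independent of $p_0$.

Let $k_0\subset\C$ be a countable algebraically closed field over which $E$ and the point $\hbar$ are defined. We scale the $\kappa_i$ by a common constant so that they are defined over $k_0$. Call $p$ {\em generic} if the points $p_j\in E$ are algebraically independent over $k_0$. Any two generic choices are conjugate, as points of $E^{s+2}$, under ${\rm Aut}(\C/k_0)$.

\begin{prop}\label{cones}
Let $p$ be generic. If $[i,j]$ is a block or is $[s,s+1]$, the cone of $D_i\to D_j$ is a constant stable object of class $d_j-d_i$. For the block $[0,s]$ its point is $\ell_sp_s-p_0-r\hbar$.
\end{prop}

\pf We begin with a single map. Make $v_j$ vertical. If $j-1$ is simple, then $D_{j-1}=L_F$ for a line bundle $L$. The map $f_j$ is a surjection with kernel $L(-\sum_i(\nu_{j,i}))$. This kernel is constant, because $\sum_i\nu_{j,i}=\ell_jp_j$.

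If $j+1$ is simple, then $D_{j+1}=L'_F[1]$. Left multiplication by the $\sigma_{j,i}$ identifies $D_j$ with $\bigoplus\cO_{\mu_i}\otimes_{K_j}F$, where $\mu_i=\nu_{j,i}+\hbar-\hbar/\ell_j$. So the cone of $f_{j+1}$ is $L'(\sum_i(\mu_i))[1]$. It is constant, because $\sum\mu_i=\ell_jp_j+(\ell_j-1)\hbar$. Adding up the points of these cones gives the formula in the statement.

Now let $[i,j]$ be cut at $m$. By induction we have exact triangles
$$
D_i\to D_m\stackrel{g}{\to}B_{1,F},\qquad B_{2,F}[-1]\stackrel{h}{\to}D_m\to D_j,
$$
with $B_1,B_2$ stable of classes $b_1,b_2$. The cone of $D_i\to D_j$ is the extension of $B_{2,F}$ by $B_{1,F}$ with class $gh\in{\rm Ext}^1(B_2,B_1)\otimes F\simeq F$. We must show that $gh\ne0$. This statement does not depend on the $\varepsilon$'s and is invariant under ${\rm Aut}(\C/k_0)$. So it suffices to prove it for one generic $p$.

Write $gh=\sum_ag_ah_a$, according to the summands $X_a$ of $D_m$. We have $g_a\ne0$ because $\Hom(X_a,D_i)=0$. Likewise $h_a\ne0$ because $\Hom(D_j,X_a)=0$.

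Let $F''\subset F$ be generated by all the fields $K_l$ and by the shifts at the nodes other than $m$. Then $K_m$ is central in $F''$. We may take the coefficients of $g_a$ in $F''$, and those of $h_a$ in $T_{m,a}^{-1}F''$. The $T_{m,a}^{-1}$ are linearly independent over $F''$. So it suffices to arrange that $g_1h_1\ne0$.

In coordinates, $g_1h_1$ is the product of a nonzero row, a matrix $\pi$ over $K_m$ and a nonzero column. Here $\pi$ is the matrix of the composition pairing
$$
\Hom(X_{v_m}(\nu_{m,1}),B_1)\times\Hom(B_2[-1],X_{v_m}(\nu_{m,1}))\to K_m .
$$
The points $\nu_{m,1}$, $y(B_1)$, $y(B_2)$ are algebraically independent over $k_0$. So $\pi\ne0$ by Lemma \ref{dict}.

Take $\chi,\chi'$ with $\chi(v_m)=\chi(b_1)=0$ and $\chi'(v_m)=\chi'(b_2)=0$. Apply $t_\chi$ to the part of the sequence from $D_i$ to $D_m$, and $t_{\chi'}$ to the part from $D_m$ to $D_j$. The two parts still fit together at $D_m$ and form a sequence of the same kind. Its constants differ from the old ones by torsion points, so they are generic.

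For the new sequence $\pi$ is replaced by $\rho(\chi)\pi\rho'(\chi')$, where $\rho,\rho'$ are absolutely irreducible projective representations. These products span all matrices over $K_m$. If $g_1h_1$ vanished for every $\chi,\chi'$, then every entry of the row times every entry of the column would vanish. This is impossible in a skew field. \qed

\subsection{Recovering the factors}

Put
\begin{equation}\label{F0}
F_0:=\cK_{\ell_1}\hot\cdots\hot\cK_{\ell_{s-1}}\hot K_s^\sym\subset F .
\end{equation}
We say that a diagram starting at $D_0$ {\em descends} to a skew subfield $F'\supset\C$ if it is isomorphic to one defined over $F'$, by an isomorphism which is the identity on $D_0=X_{v_0}(p_0)_F$.

\begin{prop}\label{invert}
Let $p$ be generic. The sequence $D_0\to\cdots\to D_s$ descends to $F_0$. If the composite $D_0\to D_s$ descends to $F'\subset F_0$, then $F'=F_0$.
\end{prop}

\pf Let $j$ be a multiple node. Make $v_j$ vertical, and let $L,L'$ be as above. The divisor $Z=\sum_i(\nu_{j,i})$ is defined over $K_j^\sym$, and $f_j$ identifies $D_j$ with $L|_Z\otimes_{K^\sym_j}F$.

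By Serre duality, a morphism from $D_j$ to $L'_F[1]$ is a right $K_j^\sym$-linear map $H^0(L\otimes L'^{-1}|_Z)\to F$. In a rational trivialization, $f_{j+1}$ is the map $\psi\mapsto\sum_i\sigma_{j,i}\psi(\nu_{j,i})$. Its image is $\cP$. Multiply $D_{j+1}$ and all later objects on the left by $P^{-1}$; this commutes with the later maps. The image of $f_{j+1}$ becomes $P^{-1}\cP\subset\cK_{\ell_j}$. Doing this at each multiple node proves the first assertion. We keep this normalization.

Suppose now that the composite descends to $F'$. We first show that the whole sequence does. Let a block $[i,j]$ be cut at $m$, and suppose that $D_i\to D_j$ has been identified with the base change of $D_i'\to D_j'$. The cone of the latter is $B_{F'}$, with $B$ stable. Since $\det(b,b_2)=1$, the space $\Hom(B,B_2)$ is a line. Let $D_m'$ be the fibre of $D'_j\to B_{F'}\to B_{2,F'}$.

By the octahedral axiom, $D_m$ is the fibre of the same map over $F$. So $D_m\simeq D'_m\otimes F$ compatibly with the maps to $D_j$. The map $D'_i\to D'_j$ lifts to $D'_m$. Over $F$ the lift is unique, because $\Hom(D_i,B_{2,F}[-1])=0$ by (\ref{args}). Going through all the cuts, we obtain a sequence $(D'_j)$ over $F'$ and compatible isomorphisms $u_j:D'_j\otimes F\to D_j$ with $u_0=1$.

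We now go from left to right. We show that the $u_j$ can be taken to be identities, and that $F'$ contains each factor of (\ref{F0}). Suppose that $j-1$ is simple and $u_{j-1}=1$. If $j$ is simple too, then $f_j$ is a nonzero constant morphism, so $u_j\in F'$ and we can absorb it.

Let $j$ be multiple. The kernel of $L_{F'}\to D'_j$ becomes $L(-Z)$ over $F$. Let $L_0$ be the constant line bundle isomorphic to $L(-Z)$. The line in $\Hom(L_0,L)\otimes F$ spanned by the section with divisor $Z$ is then defined over $F'$. The ratios of the coordinates of this section generate $K_j^\sym$. Hence $K_j^\sym\subset F'$, and we can take $D'_j=L|_Z\otimes F'$ and $u_j=1$.

If $j<s$, then $u_{j+1}$ is an element of $F$ with $u_{j+1}^{-1}P^{-1}\cP\subset F'$. Since $1\in P^{-1}\cP$, we get $u_{j+1}\in F'$ and $P^{-1}\cP\subset F'$. Lemma \ref{gen} gives $\cK_{\ell_j}\subset F'$. \qed

\section{The function field}

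Let $\cS:=D(Q_{3,1}(E,\hbar/3))$ be the function field of the Sklyanin plane.

\begin{thm}[Main Theorem]\label{main}
Let $n>k\ge1$ be coprime and put $c=\gcd(n,k+1)$. For every admissible $\tau$ there is an isomorphism of $\C$-algebras
$$
D(Q_{n,k}(E,\tau))\simeq
\underbrace{\cS\hot\cdots\hot\cS}_{(n-c)/2}\hot\ \C(t_1,\dots,t_{c-1}).
$$
In particular this holds for all but countably many $\tau$. If $k=1$, it holds for all $\tau$ with $n\tau\notin\Gamma$.
\end{thm}

\begin{thm}\label{noether}
For every $\hbar\notin\Gamma$ and every $\ell\ge2$ we have $\cK_\ell\simeq\cS^{\hot(\ell-1)}$.
\end{thm}

Let $w_0,\dots,w_e$ be the chain of $n/k$. Consider the triangle
$$
d_0=w_e,\qquad d_s=w_e-w_0=nw_1-(k+1)w_0 .
$$
Its determinant is $n$ and its third side is $b=-w_0$. Subdivide it as in 4.2, with $\ell_1=1$. Then $\ell_s=c$, and (\ref{count}) gives $r=(n-c)/2$. By Pick's formula, this is the number of interior lattice points of the triangle.

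By (\ref{last}), the sequence $w_0,\dots,w_e=v_0,\dots,v_{s+1}$ is a chain. So Theorem \ref{RLL} applies, and the spaces $U$ are those of $Q_{n,k}$. The relations of $Q_{n,k}$ will be satisfied by the null vectors of the L-operator.

\subsection{The null vector}

Put
$$
N_p(\gamma):=\{h\in\Hom(X_{w_0}(\gamma)_F,D_0)\mid fh=0\}\subset U(\gamma,p_0)^*\otimes F .
$$
Make $v_0$ vertical. Then $D_0=\cO_{p_0}\otimes F$, $D_1=L_F[1]$ and $D_{s+1}=\cC_F[1]$, where $L$ is a line bundle and $\cC$ a vector bundle. Put $\bar f=f_{s+1}\cdots f_2$. This is a bundle map $L_F\to\cC_F$ which does not depend on $p_0$. Up to a nonzero complex factor, $f$ is its value $\bar f(p_0)\in\cC|_{p_0}\otimes F$.

\begin{prop}\label{null}
Let $p$ be generic. Put $\beta=p_0-cp_s+r\hbar$ and $\cB=X_{w_0}(\beta)$.
\begin{itemize}
\item[(a)] $N_p(\gamma)$ is a line over $F$ if $\gamma=\beta$ in $E$, and is zero otherwise.
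\item[(b)] There are a constant map $z:L(p_0)\to\cB$ and a map $S:\cB_F\to\cC(p_0)_F$ with $Sz=\bar f$. The polar part of $S$ at $p_0$ is $\bar f(p_0)h$. Here $h$ spans $N_p(\beta)$, and $hz$ is the quotient map $L(p_0)\to\cO_{p_0}$.
\item[(c)] The space $h(U(\beta,p_0))$ contains $1$ and generates $F_0$.
\end{itemize}
\end{prop}

\pf Let $M$ be the cone of $f$. By Proposition \ref{cones} there is an exact triangle $\cB_F[1]\to M\to Y_F$, with $Y$ stable of class $d_{s+1}-d_s$. By (\ref{last}), the object $X_{w_0}(\gamma)[1]$ has no morphisms to $Y$, $Y[-1]$ or $D_{s+1}$. Therefore
$$
N_p(\gamma)=\Hom(X_{w_0}(\gamma)_F[1],M)=\Hom(X_{w_0}(\gamma),\cB)\otimes F .
$$
This is (a). In particular $f\neq0$.

The cone of $f_1$ is $L(p_0)_F[1]$. The object $M[-1]$ is the subsheaf $\cC_F+\bar f(L(p_0)_F)$ of $\cC(p_0)_F$. The octahedral axiom gives maps between the cones of the successive blocks $[0,j]$, and then to $M$.

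Each map between cones of blocks is a generator of a line $\Hom(B_1,B)\otimes F$, in the notation of 4.3 and 4.4. After absorbing a scalar in the identification of $\cB_F$, their composite is a constant map $z$. It is canonical up to a complex factor.

Let $S$ be the last map $\cB_F\to M[-1]$. All these maps belong to morphisms of triangles. Hence $Sz=\bar f$, and the composite $\cB_F\to M[-1]\to D_0$ is the connecting map $h$ of the block $[0,s]$. This is (b).

The normalization of $hz$ shows that $1\in h(U)$. Since $D_0\to D_s$ descends to $F_0$, the line $N_p(\beta)$ is defined over $F_0$. So $h(U)\subset F_0$. Conversely, $D_0\to D_s$ is the map to the cone of $h$, and so it descends to the skew field generated by $h(U)$. Proposition \ref{invert} now gives (c). \qed

\subsection{The relations}

Fix a generic $p$. Let $h_m$ be the null vector of Proposition \ref{null} for the constants $(p_0+m\hbar,p_1',\dots,p'_{s+1})$. It is a linear map
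$$
h_m:U(\beta+(m-1)\hbar,\ p_0+m\hbar)\to F_0 .
$$

\begin{prop}\label{rel}
If $\sum u_1\otimes u_2\in\Rel(\beta+(m-1)\hbar,p_0+m\hbar)$, then $\sum h_{m+1}(u_2)\,h_m(u_1)=0$.
\end{prop}

\pf We may assume $m=0$. Put $\alpha=p_0$ and $\delta=p_{s+1}$. By (\ref{conj}) we may work over $\FF$ with $\Xi$ in place of $f$. This replaces $\bar f$, $S$, $h$ by $G'\bar fG$, $G'SG$, $G^{-1}hG$, with the same $G$ for $h_0$ and $h_1$. A functional $h$ then lies in $N_p(\gamma)$ if and only if
$$
\sum\Xi_p(\psi'')h(\psi')=0\qquad\mbox{for all }\psi\in W(\gamma,\delta).
$$
Three sets of constants occur. With $\tilde p=(\alpha,p'_1,\dots,p'_{s+1})$, their null vectors are as follows:
$$
\begin{array}{lll}
p:&h^-&\mbox{on }U(\beta,\alpha),\\
p':&h_1&\mbox{on }U(\beta,\alpha+\hbar),\\
\tilde p:&h_0&\mbox{on }U(\beta-\hbar,\alpha).
\end{array}
$$
Take $u\in U(\beta,\alpha)$ and $\psi\in W(\beta-\hbar,\delta+\hbar)$. Write $\psi|_{\alpha+\hbar}=\sum\psi'\otimes\psi''$, and put
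$$
M(u,\psi):=\sum\Xi_{p'}(\psi'')\cdot(1\otimes h_1)R_U(u\otimes\psi')\ \in\ U(\beta-\hbar,\alpha)\otimes\FF .
$$

{\em First step.} Let $\eta\in W(\beta,\delta)$, with $\eta|_\alpha=\sum\eta'\otimes\eta''$. The second tensor factor of $R_W(\eta\otimes\psi)$ lies in $W(\beta,\delta+\hbar)$. So it is annihilated by $L_{p'}$ followed by $h_1$, with $h_1$ placed on the right. Theorem \ref{RLL} therefore gives
$$
\sum\Xi_p(\eta'')M(\eta',\psi)=0 .
$$
Thus each component of $M(\cdot,\psi)$ lies in the line $N_p(\beta)$. We obtain
\begin{equation}\label{rank1}
M(u,\psi)=h^-(u)\,M_0(\psi)
\end{equation}
for some $M_0(\psi)$.

{\em Second step.} We compute $M_0$. Let the variable $y_e$ at the node $v_0$ be free, and consider
$$
\Psi:=(R_U\otimes1)(u\otimes\psi|_{y_e}),\qquad x_0=\beta-\hbar,\quad y_0=\beta,\quad x_e=\alpha .
$$
Fix $x=(x_1,\dots,x_{e-1})$. By (\ref{R}), $\Psi$ has the quasi-periodicity of $W(\beta,\delta+\hbar)$ in all the other variables, including $y_e$. Its only pole modulo $\Gamma$ is a simple one at $y_e=\alpha$. This pole comes from the last term of (\ref{R}), and the residue is $u\otimes\psi(x,\alpha,\cdot)$.

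Let $S,z,\bar f$ be as in Proposition \ref{null} for the constants $p'$. By Lemma \ref{dict} we have
$$
U(\beta,y_e)\otimes V(y_e,\delta+\hbar)=(\cB\otimes\cC^*)|_{y_e}.
$$
So $\Psi$ is a rational section of $\cB\otimes\cC^*$ on $E$, with complex coefficients. On the other hand $S$ is a rational section of $\cB^*\otimes\cC\otimes\FF$, with a single simple pole at $\alpha+\hbar$. Their pairing is an elliptic function with coefficients in $\FF$, and its two residues add up to zero.

The residue at $\alpha+\hbar$ is the pairing of $\bar f(\alpha+\hbar)h_1$ with $\Psi(\alpha+\hbar)$. Up to a complex factor, this is $M(u,\psi)(x)$.

Now take $u=z_\alpha$, the value of $z$ at $\alpha$. Since $Sz=\bar f$, the residue at $\alpha$ is the pairing of $\bar f(\alpha)$ with $\psi(x,\alpha,\cdot)$. But $\bar f(\alpha)$ is $\Xi_{\tilde p}$, up to a complex factor. Hence
$$
M(z_\alpha,\psi)=\epsilon\,L_{\tilde p}\psi
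$$
for a nonzero complex number $\epsilon$.

We have $L_{\tilde p}\ne0$, since $N_{\tilde p}(\beta-\hbar)$ has dimension $1<n$. So $h^-(z_\alpha)\neq0$, and (\ref{rank1}) becomes
$$
M(u,\psi)=\epsilon\,h^-(u)\,h^-(z_\alpha)^{-1}L_{\tilde p}\psi .
$$

{\em Third step.} Apply $h_0$ to this identity, placing it on the right. The right side vanishes. For $\psi'\in U(\beta-\hbar,\alpha+\hbar)$ write $R_U(u\otimes\psi')=\sum u_1\otimes u_2$, and put $\rho_u(\psi')=\sum h_1(u_2)h_0(u_1)$. We have shown that
$$
\sum\Xi_{p'}(\psi'')\,\rho_u(\psi')=0\qquad\mbox{for all }\psi\in W(\beta-\hbar,\delta+\hbar).
$$
This means $\rho_u\in N_{p'}(\beta-\hbar)$. That space is zero by Proposition \ref{null}(a), because $\hbar\notin\Gamma$. The elements $R_U(u\otimes\psi')$ span $\Rel(\beta-\hbar,\alpha)$, so the proof is complete. \qed

\subsection{Proof of Theorems \ref{main} and \ref{noether}}

By Proposition \ref{rel} and Odesskii's identity, $\xi_m=h_{-m}$ is a representation of $Q^{op}\simeq Q$ in $F_0$. We apply Lemma \ref{growth} with $N=2r+c-1=n-1$. Condition (ii) is Proposition \ref{null}(c).

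For (i), let $k_1$ be the algebraic closure of the field generated over $k_0$ by the points $p'_1,\dots,p'_{s+1}$. Choose the $\varepsilon_j$ with $j\ge2$ over $k_1$. Some automorphism of $\C$ over $k_1$ sends the point $p_0$ to $p_0+\hbar$. It acts semilinearly on $F$ and carries the image of $h_m$ onto that of $h_{m+1}$, for every $m$. This gives (i).

Hence $\xi$ is faithful. The image of (\ref{emb}) lies in $F_0$. It contains $\xi_0(Q_1)$, because $1\in\xi_0(Q_1)$. Therefore
\begin{equation}\label{step}
D(Q)\simeq\cK_{\ell_1}\hot\cdots\hot\cK_{\ell_{s-1}}\hot\C(t_1,\dots,t_{c-1}),\qquad\sum_{0<j<s}(\ell_j-1)=\frac{n-c}2 .
\end{equation}
We also see that $D(Q)$ is generated by the ratios $ab^{-1}$ with $a,b\in Q_1$.

It remains to prove Theorem \ref{noether}. We compute in two ways the function field of
$$
A=Q_{2\ell-1,1}(E,\hbar/(2\ell-1)).
$$
Its parameter is admissible by \cite{TV}.

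For $A$ we have $c=1$, and we may take the triangle $((1,0),(2,2\ell-1))$. Successive cuts give $d_j=(2,j)$ for $1\le j\le2\ell-1$. There are $\ell-1$ multiple nodes, each of multiplicity $2$. So (\ref{step}) reads
$$
D(A)\simeq\cK_2^{\hot(\ell-1)}.
$$

Next take the chain of $(2\ell-1)/1$, so that $v_0+v_2=(2\ell-1)v_1$, and give it the multiplicities $1,\ell,1$. By Theorem \ref{RLL}, the operators $\Xi$ with constants $(p_j+m\hbar/\ell_j)_j$ form a representation $\xi$ of $A$. Their coefficients are holomorphic in $p$. So $\dim\xi_m(A_d)$ takes its maximal value outside a proper analytic subset of the $p$-space. Choose a generic $p$ outside these countably many subsets. Then condition (i) of Lemma \ref{growth} holds.

The cut of the triangle $(v_0,v_2)$ is at $\ell v_1$, since $\det(\ell v_1-v_0,\,v_2-v_0)=1$. By Proposition \ref{invert}, the ratios $a^{-1}b$ of the coefficients of $f_2f_1$ generate $\cK_\ell$. As in (\ref{conj}), this gives condition (ii).

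So $\xi$ is faithful. Thus $D(A)$ is isomorphic to the skew field generated by the ratios $ab^{-1}$ with $a,b\in\xi_0(A_1)$. That field is conjugate to the one generated by the ratios $a^{-1}b$, and hence to $\cK_\ell$. We conclude that
$$
\cK_\ell\simeq D(A)\simeq\cK_2^{\hot(\ell-1)}.
$$
For $\ell=2$ this says $\cK_2\simeq\cS$. Theorem \ref{noether} follows. Substituting it in (\ref{step}) gives Theorem \ref{main}, whose last assertions come from Lemma \ref{adm} and \cite{TV}. \qed

\section{Consequences}

\subsection{Birational classification}

\begin{cor}
Let $\tau$ have infinite order and be admissible for $(n,k)$ and for $(n,k')$. The function fields of $Q_{n,k}(E,\tau)$ and $Q_{n,k'}(E,\tau)$ are isomorphic over $\C$ if and only if $\gcd(n,k+1)=\gcd(n,k'+1)$.
\end{cor}

\pf The ``if'' part is Theorem \ref{main}. For the converse we recover $c$ from $F_0$.

Order the lattice of shifts, so that each nonzero $x\in F_0$ has a leading term $aT^\mu$. Suppose that $x$ commutes with all the $K_j^\sym$. Then translation by $\hbar\mu$ fixes all symmetric functions, and so $\mu=0$. The same argument applied to $x-a$ gives $x=a$. Thus the $K_j^\sym$ generate a maximal commutative subfield.

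A central element also commutes with $\sum_{i\ne i'}T_{j,i}^{-1}T_{j,i'}$ for each $j<s$. So it is invariant under a Zariski dense group of translations at these nodes. Hence the centre is $K_s^\sym$, which has transcendence degree $c-1$. \qed

For example, if $n$ is prime, all the algebras $Q_{n,k}(E,\tau)$ with $k\neq n-1$ have the same function field for general $\tau$.

\subsection{L-operators and Ruijsenaars' operators}

The algebra of $N\times N$ L-operators with one pole for Belavin's R-matrix is identified in \cite{O} with $Q_{N^2,N-1}$. Here $c=N$, so Theorem \ref{main} gives $N(N-1)/2$ copies of $\cS$. This is the number of Weyl pairs found in \cite{GK} for $gl_N$.

Ruijsenaars' commuting operators, in the form of \cite[Theorem 2]{H}, are
$$
M_d=\sum_{|I|=d}\ \prod_{i\notin I,\ i'\in I}\frac{\theta(\lambda_i-\lambda_{i'}+g)}{\theta(\lambda_i-\lambda_{i'})}\ \prod_{i\in I}T_i ,
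$$
where $g$ is the coupling constant. Choose $\gamma$ with $\gamma(z+\hbar/\ell)=\gamma(z)\theta(z+g)/\theta(z)$, and put $G=\prod_i\gamma(\lambda_i)$. Then $G^{-1}M_dG$ has elliptic coefficients, so $G^{-1}M_1^{-d}M_dG\in\cK_\ell$.

Now take $\ell=(n-c)/2+1$. Theorems \ref{main} and \ref{noether} together give
$$
D(Q_{n,k}(E,\tau))\simeq\cK_\ell\hot\C(t_1,\dots,t_{c-1}).
$$
Up to central variables, each of these function fields is therefore the field of symmetric difference operators on a single weight space. It contains the ratios of the $\ell$-particle Ruijsenaars Hamiltonians, for every value of the coupling.

\section{Discussion}

The construction suggests an answer to the question in \cite{H} about the origin of the weight space. A generic morphism between two stable objects factors through semistable ones. The dynamical variables $\lambda_i$ are the moduli of their stable summands, and the shifts $T_i$ record how the two halves are glued.

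Several points remain open here. For $k>1$ we have proved admissibility only outside a countable set of $\tau$. It is expected for all $\tau$ with $n\tau\notin\Gamma$ \cite{CKS4}, and Theorem \ref{main} applies wherever it holds. We have described the degree zero part of the graded ring of fractions, but not the automorphism of it induced by an element of degree one. Finally, we have not determined how far the pair $(E,\hbar)$ can be recovered from a tensor power of $\cS$. This is what a birational classification with $E$ and $\tau$ varying would require.

\appendix
\section{Proof of Lemma \ref{growth}}

The argument is an isoperimetric estimate of the kind used in \cite{Z}.

Give the lattice of shifts a total group order. Each nonzero $x\in\FF$ then has a leading term $T^\mu a$, with $a$ meromorphic. At each node where $\cK_{\ell_j}$ was chosen, take $\ell_j-1$ linearly independent vectors of the root lattice, each maximal in its $S(\ell_j)$-orbit. The orbit sums of the corresponding shifts lie in $F_0$.

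Let $\zeta_1,\dots,\zeta_q$ be a transcendence basis of the field generated by all the $K_j^\sym$. Choose a point at which, for every $\mu$, the functions $T^{-\mu}\zeta_iT^\mu$ are regular and form a system of local coordinates. Let $\mathcal U\subset F_0$ be spanned by $1$, the orbit sums and the $\zeta_i$.

Put $v(x)=(\mu,{\rm ord}\,a)$. Here ${\rm ord}$ is the exponent of the lowest Taylor term at the chosen point in the graded lexicographic order, extended to quotients. For a finite-dimensional space $0\ne W\subset\FF$, the set $\Sigma=v(W\setminus0)$ has $\dim W$ elements.

Left multiplication by an orbit sum adds its maximal vector to $\mu$. Left multiplication by a suitable linear combination of $1$ and the $\zeta_i$, depending on $\mu$, adds any prescribed unit vector to ${\rm ord}\,a$. So $v(\mathcal UW\setminus0)$ contains $\Sigma$ and its translates by $N$ linearly independent vectors.

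Each line in one of these $N$ directions which meets $\Sigma$ thus contributes a point outside $\Sigma$. Apply the Loomis--Whitney inequality \cite{LW} on each coset of the span of the $N$ vectors, and add the results. We get
\begin{equation}\label{iso}
N\,(\dim\mathcal UW-\dim W)\ \ge\ (\dim W)^{1-1/N}.
\end{equation}
This holds for all $W$, and so it also holds for any conjugate of $\mathcal U$. By (ii) we may assume that $\mathcal U$ lies in the skew field generated by the ratios $a^{-1}b$.

Put $W_d=\xi_1(Q_d)$ and $w(d)=\dim W_d$. Let $\delta_d(x)=\dim(W_d+xW_d)-w(d)$. Both $\delta_d(x+y)$ and $\delta_d(xy)$ are at most $\delta_d(x)+\delta_d(y)$, and $\delta_d(x^{-1})=\delta_d(x)$. For $a,b\in\xi_0(Q_1)$, condition (i) gives
$$
\delta_d(a^{-1}b)=\dim(aW_d+bW_d)-w(d)\le w(d+1)-w(d).
$$
Hence $\dim\mathcal UW_d-w(d)\le C\,(w(d+1)-w(d))$, with $C$ independent of $d$. By (\ref{iso}), the differences $w(d+1)^{1/N}-w(d)^{1/N}$ are bounded below by a positive constant. So $w(d)\ge\epsilon d^N$ for some $\epsilon>0$.

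Suppose that $\xi_0(x)=0$ with $0\ne x\in Q_e$. Then $\xi_0$ vanishes on $xQ$. Since $Q$ is a domain, $w(d)\le\dim Q_d-\dim Q_{d-e}$, and $\dim Q_d$ is nondecreasing. Summing over the degrees up to $d$ gives
$$
e\dim Q_d\ge\epsilon'd^{N+1}
$$
with $\epsilon'>0$. So $Q$ has Gelfand--Kirillov dimension at least $N+2$, contrary to the hypothesis. \qed

\end{document}
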